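\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\mathcal{H}^{d-1}}
\newcommand{\Ld}{\mathcal{L}^d}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tsub}{\mathrel{\tilde{\subset}}}
\newcommand{\teq}{\mathrel{\tilde{=}}}
\newcommand{\wstar}{\overset{*}{\rightharpoonup}}
\newcommand{\spl}{\sigma^{+}_{\mathrm{sym}}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
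\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Quasistatic crack growth with non-interpenetration]{Quasistatic crack growth with non-interpenetration in linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of quasistatic evolutions for the Francfort--Marigo model of brittle fracture in linear elasticity under the contact condition $[u]\cdot\nu\ge 0$. The result holds in every space dimension, with no restriction on the path or the topology of the cracks. As in the static theory, displacements obey an $L^\infty$ bound, without which the contact condition is not closed. The main obstacle is that the jump transfer lemma is false under the constraint. We identify limiting cracks by a one-sided version of the $\sigma^p_{\rm sym}$-convergence of Crismale and Friedrich, show that they are created with multiplicity one, and deduce enough flatness to transfer jumps without violating the constraint.
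\end{abstract}

\maketitle

\section{Introduction}

The two lips of a crack may separate or slide along each other, but they cannot pass through each other. In linear elasticity this is expressed by the unilateral condition
\begin{equation}\label{eq:contact}
[u]\cdot\nu_u\ge 0\qquad\text{on }J_u,
\end{equation}
where $J_u$ is the jump set of the displacement $u$, $\nu_u$ is its normal, and $[u]$ is the jump. Condition \eqref{eq:contact} is what distinguishes compression from tension. Without it, the Griffith energy is invariant under $u\mapsto -u$, and a compressed body breaks exactly like a stretched one (see e.g.\ \cite{AMM} for the mechanical background).

In the variational theory of {\sc Francfort and Marigo} \cite{FM}, the crack path is selected by energy minimization. Continuous-time evolutions were first constructed for planar cracks with a bounded number of components, by {\sc Dal Maso and Toader} \cite{DT} and {\sc Chambolle} \cite{Cha}. Arbitrary cracks were treated by {\sc Francfort and Larsen} \cite{FL} in antiplane shear, by {\sc Dal Maso, Francfort, and Toader} \cite{DFT} in nonlinear elasticity, and by {\sc Friedrich and Solombrino} \cite{FS} in planar linear elasticity. None of these works imposes a contact condition. {\sc Dal Maso and Lazzaroni} \cite{DL} included the Ciarlet--Ne\v{c}as condition in finite elasticity, for bodies confined to a bounded container. Their theory needs coercivity in the full gradient and does not cover \eqref{eq:contact}. Under \eqref{eq:contact}, the static problem has been studied for uniformly bounded displacements, see \cite{CCF} and also \cite{GP}. Evolutions, to our knowledge, have only been obtained along a prescribed crack path, see e.g.\ \cite{KS}.

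In this paper we construct evolutions with a free crack path under \eqref{eq:contact}. To describe the results, let a body $\Omega\subset\R^d$, $d\ge 2$, be driven by a boundary displacement $g(t)$, and neglect volume forces. A displacement $u$ and a crack $\Gamma\supset J_u$ have energy
\[
\frac12\int_\Omega\mathbb{C}e(u):e(u)\dd x+\hd(\Gamma).
\]
We require \eqref{eq:contact} and $|u-g(t)|\le M$, for an arbitrary constant $M$. Some confinement of this kind is needed already for the direct method in the static problem, see Remark~\ref{rem:bound}. We obtain the following.

\textbf{(a) Existence}: Every stable initial state is the starting point of an irreversible evolution which is globally stable and satisfies the energy balance (Theorem~\ref{thm:ex}).

\textbf{(b) Approximation}: Along a subsequence, the strains, the bulk energies, and the surface measures of the time-discrete evolutions converge at every time (Theorem~\ref{thm:conv}).

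\textbf{(c) Transfer of jumps}: If cracks $\Gamma_n$ nearly contain flat Lipschitz graphs around almost every point of $\Gamma$, then the jump of any competitor can be moved from $\Gamma$ to $\Gamma_n$, preserving \eqref{eq:contact} and the $L^\infty$ bound exactly (Theorem~\ref{thm:transfer}).

The usual route to (a) is the jump transfer lemma of \cite{FL}, which needs no geometric information on $\Gamma_n$. Under \eqref{eq:contact} no such lemma can hold, because finely corrugated cracks lock against sliding (Remark~\ref{rem:saw}). We must therefore show that the discrete evolutions do not produce such cracks. Let us indicate how this is done, and where the ingredients come from.

\textbf{(a), (b)} Our starting point is the $\sigma^p_{\rm sym}$-convergence introduced by {\sc Crismale and Friedrich} \cite{CF} for epitaxial films. They obtain the limit of a sequence of cracks from the Hausdorff limit of the convex sets of displacements that jump on them. Only convex combinations enter this construction, so it is compatible with \eqref{eq:contact}. It provides cracks $\Gamma(t)$ for all times. We then compare the discrete solution at one time with a convex combination of the solution at a later time and of its limit. A telescoping sum shows that almost every point of $\Gamma(t)$ is \emph{created with multiplicity one}. The principle that convergence of the crack measures can restore stability when jump transfer fails is due to \cite{CF26}, in the context of cohesive fracture.

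At points of multiplicity close to one we count intersections with lines, as is done in \cite[Section~6.1]{CF} for limits of graphs. Most lines meet the crack exactly once, and from this we extract a Lipschitz graph. Slicing also replaces the coarea formula in the regularity theory of \cite{Lab,LL}, and a purely geometric planar statement in the same spirit is proved in \cite{CDOV}. Since cracks only grow, the graph remains available at all later times.

\textbf{(c)} We first open the crack of the competitor slightly. As in \cite{CFS}, we use the Korn inequality of \cite{CCS} to replace the competitor by a Sobolev function on each side of the crack. Gluing this replacement to the original function violates \eqref{eq:contact} on a small set. We carry the excess volume to the open crack through thin rigid rods, which slide along their own axis and thus cost no elastic energy. The rods have to be split repeatedly, so that the correction becomes uniformly small.

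Section~\ref{sec:main} contains the precise statements, and Section~\ref{sec:prel} the known results that we use. Section~\ref{sec:sigma} deals with the convergence of cracks and their flatness. We prove (c) in Section~\ref{sec:transfer}, and (a), (b) in Section~\ref{sec:evol}. The splitting of the rods is carried out in Appendix~\ref{sec:app}.

\section{The model and statement of the main results}\label{sec:main}

Let $d\ge2$ and let $\Omega\subset\Omega'\subset\R^d$ be bounded Lipschitz domains. The Dirichlet boundary is $\partial_D\Omega:=\partial\Omega\cap\Omega'$. We assume that $\partial\Omega$ is of class $C^1$ in a neighborhood of $\hd$-a.e.\ point of $\partial_D\Omega$, as is the case for piecewise smooth domains. A \emph{crack} is a countably $(\hd,d-1)$-rectifiable Borel set $\Gamma\subset\overline\Omega\cap\Omega'$ with $\hd(\Gamma)<\infty$. The symbols $\tsub$ and $\teq$ denote inclusion and equality up to $\hd$-null sets.

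\subsection{Quasistatic evolutions with unilateral contact}

We fix $M>0$ and set
\[
\A:=\big\{w\in SBD^2(\Omega')\colon\ |w|\le M,\quad w=0\text{ in }\Omega'\setminus\Omega,\quad [w]\cdot\nu_w\ge0\ \ \hd\text{-a.e.\ on }J_w\big\}.
\]
The space $SBD^2$ is recalled in Section~\ref{sec:prel}. The loads are $g\in C^1([0,T];H^1(\Omega';\R^d))$ and $f\in C^1([0,T];L^2(\Omega;\R^d))$. The admissible displacements at time $t$ are the functions $u=g(t)+w$ with $w\in\A$. Since $u$ and $w$ have the same jumps, we take $w$ as the unknown. The bulk energy is
\[
\F(t,w):=\frac12\int_\Omega\mathbb{C}\,e(g(t)+w):e(g(t)+w)\dd x-\int_\Omega f(t)\cdot(g(t)+w)\dd x.
\]
The elasticity tensor $\mathbb{C}=\mathbb{C}(x)$ is measurable, bounded, symmetric, and uniformly positive definite on symmetric matrices. With $u=g(t)+w$, the power of the loads is
\[
\partial_t\F(t,w)=\int_\Omega\big(\mathbb{C}\,e(u):e(\dot g(t))-\dot f(t)\cdot u-f(t)\cdot\dot g(t)\big)\dd x .
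\]

\begin{definition}\label{def:evol}
A pair $(w,\Gamma)$, with $w\in\A$ and $\Gamma$ a crack, is \emph{stable at time $t$} if $J_w\tsub\Gamma$ and
\begin{equation}\label{eq:stab}
\F(t,w)\le\F(t,v)+\hd(J_v\setminus\Gamma)\qquad\text{for all }v\in\A.
\end{equation}
A \emph{quasistatic evolution} is a family $(w(t),\Gamma(t))_{t\in[0,T]}$ such that
\begin{itemize}
\item[(i)] $\Gamma(t)\tsub\Gamma(s)$ for $t\le s$;
\item[(ii)] $(w(t),\Gamma(t))$ is stable at time $t$, for every $t$;
\item[(iii)] $t\mapsto\partial_t\F(t,w(t))$ is integrable, and $\E(t):=\F(t,w(t))+\hd(\Gamma(t))$ satisfies
\[
\E(t)=\E(0)+\int_0^t\partial_t\F(s,w(s))\dd s\qquad\text{for every }t\in[0,T].
\]
\end{itemize}
\end{definition}

\begin{theorem}[Existence]\label{thm:ex}
For every pair $(w_0,\Gamma_0)$ which is stable at time $0$, there is a quasistatic evolution with $(w(0),\Gamma(0))=(w_0,\Gamma_0)$.
\end{theorem}

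The evolution is obtained from the usual incremental scheme. Let $t_n^i:=iT/n$ and $(w_n^0,\Gamma_n^0):=(w_0,\Gamma_0)$. For $i=1,\dots,n$, choose
\begin{equation}\label{eq:scheme}
w_n^i\in\operatorname*{argmin}_{v\in\A}\big\{\F(t_n^i,v)+\hd(J_v\setminus\Gamma_n^{i-1})\big\},\qquad\Gamma_n^i:=\Gamma_n^{i-1}\cup J_{w_n^i}.
\end{equation}
Minimizers exist by Theorem~\ref{thm:comp} below. One such step at time $0$ produces a stable initial pair from any given crack. We set $(w_n(t),\Gamma_n(t)):=(w_n^i,\Gamma_n^i)$, where $i$ is the largest index with $t_n^i\le t$.

\begin{theorem}[Convergence of the discrete evolutions]\label{thm:conv}
There are a subsequence, independent of $t$, and an evolution as in Theorem~\ref{thm:ex} such that, for every $t\in[0,T]$,
\begin{gather*}
e(w_n(t))\to e(w(t))\ \text{ in }L^2,\qquad \F(t,w_n(t))\to\F(t,w(t)),\\
\hd\mres\Gamma_n(t)\wstar\hd\mres\Gamma(t)\quad\text{as measures on }\R^d .
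\end{gather*}
\end{theorem}

\begin{remark}[The role of $M$]\label{rem:bound}
In $(0,1)\times(-1,1)$, let $u_n=0$ for $x_2<0$, $u_n=ne_1$ in the wedge $0<x_2<x_1/n$, and $u_n=-e_2$ above the wedge. Then $e(u_n)=0$, the jump sets have bounded length, and $[u_n]\cdot\nu_{u_n}=0$. The limit in measure is $-e_2\chi_{\{x_2>0\}}$, which violates \eqref{eq:contact}. Thus bounds on the Griffith energy alone do not preserve the contact condition. We make no claim for $M=\infty$.
\end{remark}

\subsection{Transfer of jumps}

We say that $v_n\in\A$ \emph{converges weakly} to $v$ if $v_n\to v$ in $L^2$ and $\|e(v_n)\|_{L^2}+\hd(J_{v_n})$ is bounded.

\begin{remark}[Failure of the jump transfer lemma]\label{rem:saw}
Let $\Omega=\Omega'=(-1,1)^2$ and let $\Gamma_n$ be the graph of $x_1\mapsto n^{-1}\operatorname{dist}(nx_1,\mathbb{Z})$. The functions equal to $Me_2$ above $\Gamma_n$ and to $0$ below belong to $\A$. Their limit jumps on all of $\Gamma=(-1,1)\times\{0\}$.

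Now let $v_n\in\A$ converge weakly to $v$, with $\mathcal{H}^1(J_{v_n}\setminus\Gamma_n)\to0$. Every segment of $\Gamma_n$ is parallel or orthogonal to $\xi=(\pm1,1)$, so that $([v_n]\cdot\xi)(\nu_{v_n}\cdot\xi)\ge0$ on $\Gamma_n$. In the limit we get $\mathrm{E}v\,\xi\cdot\xi\ge e(v)\xi\cdot\xi\,\mathcal{L}^2$ as measures, whence $[v]\cdot e_2\ge|[v]\cdot e_1|$ on $\Gamma$. The admissible sliding $Me_1\chi_{\{x_2>0\}}$ therefore cannot be transferred to $\Gamma_n$.
\end{remark}

The following property excludes this behavior. For $\nu\in\mathbb{S}^{d-1}$ we fix an open cube $Q^\nu=Q^{-\nu}$, centered at $0$, with side $2$ and two faces orthogonal to $\nu$. An \emph{$\eta$-graph} in $x+rQ^\nu$ is a set
\[
S=\{x+r(y+\psi(y)\nu)\colon y\in Q^\nu\cap\nu^\perp\},\qquad|\psi|\le\eta,\quad\operatorname{Lip}(\psi)\le\eta .
\]
We put
\[
\alpha_\eta(x,\nu,r;\Gamma):=r^{1-d}\inf\big\{\hd(S\setminus\Gamma)\colon S\text{ is an $\eta$-graph in }x+rQ^\nu\big\}.
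\]
This quantity is nonincreasing in $\eta$ and in $\Gamma$.

\begin{definition}\label{def:flat}
A sequence of cracks $(\Gamma_n)_n$ is \emph{flat along} a crack $\Gamma$ if, for $\hd$-a.e.\ $x\in\Gamma$,
\[
\lim_{r\to0}\ \limsup_{n\to\infty}\ \alpha_\eta(x,\nu_\Gamma(x),r;\Gamma_n)=0\qquad\text{for all }\eta\in(0,1).
\]
\end{definition}

\begin{theorem}[Jump transfer with non-interpenetration]\label{thm:transfer}
Let $(\Gamma_n)_n$ be flat along $\Gamma$. For every $v\in\A$ there are $v_n\in\A$ such that $v_n\to v$ and $e(v_n)\to e(v)$ in $L^2$, and
\[
\limsup_{n\to\infty}\hd(J_{v_n}\setminus\Gamma_n)\le\hd(J_v\setminus\Gamma).
\]
\end{theorem}

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

We write $y=(y',y_d)\in\R^{d-1}\times\R$ and $Q:=(-1,1)^d$. The letter $C$ denotes constants that depend only on $d$. For a subset $B$ of a hyperplane, $|B|:=\hd(B)$, and $P(B)$ is the perimeter of $B$ within that hyperplane. We refer to \cite{AFP} for sets of finite perimeter and rectifiable sets. If $Z\subset\R^d$ has finite perimeter and outer normal $\nu_Z$, and $b\in\R^d$, then
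\begin{equation}\label{eq:rod}
\Div(b\chi_Z)=-(b\cdot\nu_Z)\,\hd\mres\partial^*Z.
\end{equation}
When $Z$ is a cylinder parallel to $b$, only its two ends contribute to \eqref{eq:rod}.

Let $\Gamma$ be a crack, $\mu$ a finite measure, and $\phi\in L^1$. For $\hd$-a.e.\ $x\in\Gamma$ we have, as $r\to0$,
\begin{equation}\label{eq:blow}
r^{1-d}\mu(x+r\,\cdot)\wstar\Theta(\mu,x)\,\hd\mres\nu_\Gamma(x)^\perp,\qquad r^{1-d}\int_{B_r(x)}|\phi|\dd y\to0 .
\end{equation}
Here $\Theta(\mu,\cdot)$ is the $(d-1)$-dimensional density of $\mu$. It agrees a.e.\ on $\Gamma$ with the Radon--Nikodym derivative of $\mu$ with respect to $\hd\mres\Gamma$.

\subsection{$SBD$ functions}

The space $SBD^2(U)$ consists of the $v\in L^1(U;\R^d)$ whose symmetrized distributional gradient is a finite measure of the form
\[
\mathrm{E}v=e(v)\Ld+[v]\odot\nu_v\,\hd\mres J_v,\qquad e(v)\in L^2,\quad\hd(J_v)<\infty .
\]
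The set $J_v$ is rectifiable. Given $\xi\in\mathbb{S}^{d-1}$, on almost every line parallel to $\xi$ the slice $s\mapsto v(y+s\xi)\cdot\xi$ is an $SBV$ function. Its approximate derivative is $e(v)\xi\cdot\xi$, and it jumps only at points of $J_v$. See \cite{ACD} for these facts.

The singular part of the divergence is $\Div^sv=([v]\cdot\nu_v)\hd\mres J_v$, so the contact condition reads $\Div^sv\ge0$. Consequently,
\begin{equation}\label{eq:convex}
\varphi v+(1-\varphi)w\in\A\qquad\text{for all }v,w\in\A\text{ and }\varphi\in C^1(\R^d;[0,1]).
\end{equation}

\begin{theorem}[Compactness]\label{thm:comp}
Let $v_n\in\A$ with $\|e(v_n)\|_{L^2}+\hd(J_{v_n})$ bounded. Then a subsequence converges weakly to some $v\in\A$. Along it, $e(v_n)\rightharpoonup e(v)$ in $L^2$ and
\[
\hd\big((J_v\cap U)\setminus\Gamma\big)\le\liminf_{n\to\infty}\hd\big((J_{v_n}\cap U)\setminus\Gamma\big)
\]
for every open set $U$ and every crack $\Gamma$.
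\end{theorem}

\begin{proof}
Compactness in $SBD^2$ and the case $\Gamma=\emptyset$ are proved in \cite{BCD}. For general $\Gamma$, apply this case to $U\setminus K$, with $K\subset\Gamma$ compact and $\hd(\Gamma\setminus K)$ small. The distributional inequality $\Div v_n\ge\operatorname{tr}e(v_n)$ passes to the limit, so $v\in\A$.
\end{proof}

We also use the following two results. They are special cases of \cite[Theorem~4.1]{CCS} and \cite[Lemma~4.3]{CF}, respectively.

\begin{theorem}[Sobolev replacement]\label{thm:CCS}
For every bounded Lipschitz domain $U\subset\R^d$ there is $c_U>0$ with the following property. For each $v\in SBD^2(U)$ there are a set of finite perimeter $\omega\subset U$ and $\hat v\in H^1(U;\R^d)$ with $\hat v=v$ in $U\setminus\omega$ and
\[
\hd(\partial^*\omega)+\Ld(\omega)^{\frac{d-1}{d}}\le c_U\hd(J_v),\qquad\|e(\hat v)\|_{L^2(U)}\le c_U\|e(v)\|_{L^2(U)}.
\]
\end{theorem}

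\begin{lemma}\label{lem:sum}
Let $y_i\in SBD^2(\Omega')$, $i\in\N$, satisfy $\|e(y_i)\|_{L^2}\le1$ and $\hd(\bigcup_iJ_{y_i})<\infty$. Then there are $c_i>0$ with $\sum_ic_i\le1$ such that $v=\sum_ic_iy_i$ satisfies $J_v\teq\bigcup_iJ_{y_i}$.
\end{lemma}

\section{The $\spl$-convergence of cracks}\label{sec:sigma}

We adapt \cite[Definition~4.1]{CF}, which in turn builds on \cite{DFT}, to the convex set $\A$. Owing to the bound $M$, no set on which the displacements diverge is needed.

\begin{definition}[$\spl$-convergence]\label{def:sigma}
A sequence of cracks $(\Gamma_n)_n$ with bounded measure \emph{$\spl$-converges} to a crack $\Gamma$ if:
\begin{itemize}
\item[(i)] whenever $n_k\to\infty$ and $v_k\in\A$ with $J_{v_k}\tsub\Gamma_{n_k}$ converge weakly to $v$, we have $J_v\tsub\Gamma$;
\item[(ii)] there are $v_n\in\A$ with $J_{v_n}\tsub\Gamma_n$ which converge weakly to some $v$ with $J_v\teq\Gamma$.
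\end{itemize}
\end{definition}

\begin{theorem}[Compactness for increasing families]\label{thm:helly}
Let $t\mapsto\Gamma_n(t)$, $t\in[0,T]$, be increasing families of cracks with $\hd(\Gamma_n(T))\le L$. Along a subsequence independent of $t$, for every $t$ the cracks $\Gamma_n(t)$ $\spl$-converge to a crack $\Sigma(t)$, and $\hd\mres\Gamma_n(t)\wstar\mu_t$ in $\R^d$. For $t\le s$ we have
\[
\Sigma(t)\tsub\Sigma(s),\qquad\hd\mres\Sigma(t)\le\mu_t\le\mu_s .
\]
\end{theorem}

\begin{proof}
We follow the method of \cite[Theorem~4.2]{CF}. By Theorem~\ref{thm:comp}, the sets
\begin{align*}
X&:=\{v\in\A\colon\|e(v)\|_{L^2}\le1,\ \hd(J_v)\le L\},\\
X(\Gamma)&:=\{v\in\A\colon\|e(v)\|_{L^2}\le1,\ J_v\tsub\Gamma\}
\end{align*}
are compact in $L^2$. Each $X(\Gamma_n(t))$ is a convex subset of $X$ containing $0$. The functions $\operatorname{dist}(v,X(\Gamma_n(t)))$ are bounded, $1$-Lipschitz in $v\in X$, and monotone in $t$. We apply Helly's theorem for $v$ in a countable dense subset of $X$. Along a diagonal subsequence, these functions converge uniformly on $X$ for every $t$. Hence $X(\Gamma_n(t))$ converges in the Hausdorff distance to a compact convex set $\mathcal{K}(t)\subset X$ containing $0$.

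Fix $t$, let $(y_i)_i$ be dense in $\mathcal{K}(t)$, and set $\Sigma(t):=\bigcup_iJ_{y_i}$. For $v,v'\in\mathcal{K}(t)$ we have $J_{(1-\lambda)v+\lambda v'}\teq J_v\cup J_{v'}$ for all but countably many $\lambda\in(0,1)$. By convexity and induction, $\hd(\Sigma(t))\le L$.

Since $X(\Sigma(t))$ is closed, it contains $\mathcal{K}(t)$. This gives (i), after multiplying the functions by a small positive constant. The function provided by Lemma~\ref{lem:sum} belongs to $\mathcal{K}(t)$, since its coefficients are positive with sum at most $1$. This gives (ii). Property (ii) at time $t$ and property (i) at time $s$ yield $\Sigma(t)\tsub\Sigma(s)$.

The measures converge along a further subsequence, by Helly's theorem applied to $t\mapsto\int_{\Gamma_n(t)}\phi\dd\hd$ for a countable dense set of continuous $\phi\ge0$. Finally, $\hd\mres\Sigma(t)\le\mu_t$ follows from (ii) and Theorem~\ref{thm:comp}.
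\end{proof}

In Remark~\ref{rem:saw} the limit measure has density $\sqrt2$. We now show that a density close to $1$ forces flatness. It is essential that $\eps$ below does not depend on the jump of $v$.

\begin{proposition}[Flatness]\label{prop:flat}
For every $\eta\in(0,1)$ there is $\eps=\eps(d,\eta)\in(0,1)$ with the following property. Let $\Gamma_n$ be cracks with $\hd\mres\Gamma_n\wstar\mu$. Let $v_n\in\A$ with $J_{v_n}\tsub\Gamma_n$ converge weakly to $v$, and suppose that $|e(v_n)|$ converges weakly in $L^2$. Then, for $\hd$-a.e.\ $x_0\in J_v$ with $\Theta(\mu,x_0)\le1+\eps$,
\[
\limsup_{r\to0}\ \limsup_{n\to\infty}\ \alpha_\eta(x_0,\nu_v(x_0),r;\Gamma_n)\le\eta .
\]
\end{proposition}

\begin{proof}
Let $x_0\in J_v$ satisfy \eqref{eq:blow} for $\mu$ and for the weak limit $\phi$ of $|e(v_n)|$, with $\Theta:=\Theta(\mu,x_0)\le1+\eps$. We use coordinates in which $\nu_v(x_0)=e_d$ and $Q^{e_d}=Q$. Set $a^\pm:=v^\pm(x_0)$ and $\zeta:=a^+-a^-\ne0$.

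Suppose that the conclusion fails. A diagonal argument gives $r_k\to0$ and $n_k\to\infty$ such that $u_k:=v_{n_k}(x_0+r_k\,\cdot)$ and $\Gamma_k':=(\Gamma_{n_k}-x_0)/r_k$ satisfy
\begin{gather}
u_k\to a^+\chi_{\{y_d>0\}}+a^-\chi_{\{y_d<0\}}\quad\text{and}\quad e(u_k)\to0\qquad\text{in }L^1_{\rm loc}(\R^d),\label{eq:f1}\\
\hd\mres\Gamma_k'\wstar\Theta\,\hd\mres\{y_d=0\},\label{eq:f2}\\
\hd(S\setminus\Gamma_k')>\eta\quad\text{for every $\eta$-graph $S$ in }Q.\label{eq:f3}
\end{gather}
We write $J_k:=J_{u_k}\tsub\Gamma_k'$ and orient its normal $\nu_k$ so that $\nu_k\cdot e_d\ge0$. The symbol $o(1)$ refers to $k\to\infty$ with all other parameters fixed.

\emph{Step 1: Counting intersections with lines.} Let $\Lambda:=(-3,3)^{d-1}\times\{0\}$. Consider $\xi\in\mathbb{S}^{d-1}$ with $\xi_d>0$ and $\xi\cdot\zeta\ne0$. For $p\in\Lambda$ let $I_p:=\{p+s\xi\colon|s|<1\}$ and $N_k(p):=\#(J_k\cap I_p)$. Let $R_\xi:=\bigcup_{p\in\Lambda}I_p$, and let $\pi_\xi\colon R_\xi\to\Lambda$ be the projection along $\xi$. By the area formula,
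\begin{equation}\label{eq:area}
\xi_d\int_YN_k\dd p=\int_{J_k\cap\pi_\xi^{-1}(Y)}|\nu_k\cdot\xi|\dd\hd\qquad\text{for Borel sets }Y\subset\Lambda.
\end{equation}
Let $\beta_k(p)$ be the sum of $\int_{I_p}|e(u_k)|$ and of the $L^1(I_p)$-distance between $u_k$ and its limit. By \eqref{eq:f1}, $\beta_k\to0$ in $L^1(\Lambda)$. For a.e.\ $p$ with $N_k(p)=0$, the slice of $u_k\cdot\xi$ has no jump, and so $|\xi\cdot\zeta|\le2\beta_k(p)$. Therefore
\begin{equation}\label{eq:N0}
|\{N_k=0\}|\to0 .
\end{equation}

By \eqref{eq:f2}, we have $\hd(J_k\cap R_\xi)\le(1+\eps)|\Lambda|+o(1)$, and $\hd(J_k\cap(R_\xi\triangle R_{\bar\xi}))\to0$ for any other such direction $\bar\xi$. We apply \eqref{eq:area} and \eqref{eq:N0} to $\bar\xi$, and then let $\bar\xi\to e_d$. This gives
\begin{equation}\label{eq:lower}
\liminf_{k\to\infty}\int_{J_k\cap R_\xi}\nu_k\cdot e_d\dd\hd\ge|\Lambda| .
\end{equation}
Since $|\nu_k-e_d|^2=2(1-\nu_k\cdot e_d)$, H\"older's inequality yields
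\[
\int_{J_k\cap R_\xi}|\nu_k-e_d|\dd\hd\le C\sqrt\eps+o(1).
\]
Inserting this in \eqref{eq:area} and using \eqref{eq:N0}, we find
\begin{equation}\label{eq:N1}
\int_\Lambda(N_k-1)^+\dd p\le C\sqrt\eps/\xi_d+o(1).
\end{equation}
A second use of \eqref{eq:area} now gives, uniformly in $Y$,
\begin{equation}\label{eq:pull}
\hd\big(J_k\cap\pi_\xi^{-1}(Y)\big)\le|Y|+C\sqrt\eps/\xi_d+o(1).
\end{equation}

Let $\delta>0$, to be fixed below. We call $p$ \emph{good} if the slicing properties hold on $I_p$, $\beta_k(p)\le\delta$, and $J_k\cap I_p$ is a single point $p+s_0\xi$ with $|s_0|<1/4$. In this case the slice oscillates by at most $\delta$ on each side of $s_0$, so that
\begin{equation}\label{eq:good}
|(u_k(p+s\xi)-a^\pm)\cdot\xi|\le3\delta\qquad\text{for a.e.\ }s\in(-1,1)\text{ with }\pm(s-s_0)>0.
\end{equation}
By \eqref{eq:f2}, \eqref{eq:N0}, and \eqref{eq:N1}, the points that are not good lie in a Borel set $Y_k^\xi$ with
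\begin{equation}\label{eq:bad}
|Y_k^\xi|\le C\sqrt\eps/\xi_d+o(1).
\end{equation}

\emph{Step 2: Selection of a large subset of $J_k$.} Let $\ell:=2^{-d}\eta$ and
\[
J_k^*:=J_k\cap Q\cap\{|y_d|<\ell/10\},\qquad\Xi:=\{\xi\in\mathbb{S}^{d-1}\colon\xi_d\ge\ell/5\}.
\]
Then $J_k^*\subset R_\xi$ for $\xi\in\Xi$. By \eqref{eq:f2} and \eqref{eq:lower}, $\hd(J_k^*)\ge2^{d-1}-C\eps-o(1)$.

Choose unit vectors $\xi^1,\dots,\xi^{2d-1}$ with $\xi^i_d\ge9/10$ and $\xi^i\cdot\zeta\ne0$, any $d$ of which are linearly independent. If a point lies on a good segment for each $\xi^i$, then \eqref{eq:good} holds with the same sign for $d$ of these directions. Hence almost every such point belongs to one of the sets
\[
A_k^\pm:=\{|u_k-a^\pm|\le c_1\delta\},
\]
where $c_1$ depends only on the $\xi^i$. For $x\in J_k^*$ and $\rho<1/2$, the ball $B_\rho(x)$ is contained in every $R_{\xi^i}$. Denoting by $\mathcal{M}$ the maximal operator in $\R^{d-1}$, we obtain
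\begin{equation}\label{eq:max}
\Ld\big(B_\rho(x)\setminus(A_k^+\cup A_k^-)\big)\le C\rho^d\,m_k(x),\qquad m_k(x):=\max_i\,\mathcal{M}\chi_{Y_k^{\xi^i}}(\pi_{\xi^i}(x)).
\end{equation}

For $x\in J_k^*$, let $W_k(x)$ be the set of $\xi\in\Xi$ such that $x+(0,\frac12)\xi$ meets $A_k^-$ in positive length, or $x-(0,\frac12)\xi$ meets $A_k^+$ in positive length. This is a Borel condition on $(x,\xi)$. If $|\xi\cdot\zeta|>(c_1+3)\delta$ and $\pi_\xi(x)$ is good, then $\xi\notin W_k(x)$ by \eqref{eq:good}. We fix $\delta$ so small that the directions with $|\xi\cdot\zeta|\le(c_1+3)\delta$ have measure at most $\sqrt\eps$. By Fubini's theorem, \eqref{eq:pull}, \eqref{eq:bad}, and Fatou's lemma,
\begin{equation}\label{eq:W}
\limsup_{k\to\infty}\int_{J_k^*}\hd(W_k(x))\dd\hd(x)\le C\sqrt\eps/\ell .
\end{equation}
For $\lambda\in(0,1)$ define
\[
G_k:=\{x\in J_k^*\colon m_k(x)\le\lambda,\ \hd(W_k(x))\le\lambda\}.
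\]
The weak $L^1$ estimate for $\mathcal{M}$, together with \eqref{eq:pull}, \eqref{eq:bad}, and \eqref{eq:W}, shows that
\begin{equation}\label{eq:G}
\hd(G_k)\ge2^{d-1}-\frac{C\sqrt\eps}{\ell\lambda}-o(1).
\end{equation}

\emph{Step 3: The set $G_k$ lies on a graph.} Suppose that $x,z\in G_k$ satisfy $z_d-x_d>\ell|z'-x'|$. Then $\rho:=|z-x|\le\sqrt2(z_d-x_d)/\ell<1/2$. Let $B$ be the ball with center $(x+z)/2$ and radius $\ell\rho/8$. For $y\in B$, both $y-x$ and $z-y$ have length less than $\rho$ and direction in $\Xi$. Polar coordinates centered at $x$ give $\Ld(B\cap A_k^-)\le\lambda\rho^d$. Polar coordinates centered at $z$ give $\Ld(B\cap A_k^+)\le\lambda\rho^d$. With \eqref{eq:max} we get $\Ld(B)\le C\lambda\rho^d$. This is impossible if $\lambda=c\,\ell^d$ with a small dimensional constant $c$.

With this choice of $\lambda$, the set $G_k$ is contained in an $\ell$-graph $S_k$ in $Q$. Since $\hd(S_k)\le2^{d-1}\sqrt{1+\ell^2}$, estimate \eqref{eq:G} gives
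\[
\hd(S_k\setminus\Gamma_k')\le\frac\eta4+C\ell^{-d-1}\sqrt\eps+o(1).
\]
If $\eps$ is small in terms of $d$ and $\eta$, this contradicts \eqref{eq:f3}.
\end{proof}

\section{Transfer of jumps under the contact condition}\label{sec:transfer}

The proof of Theorem~\ref{thm:transfer} rests on two lemmas. The first one moves a strictly open jump onto a given flat graph.

\begin{lemma}[Local transfer]\label{lem:local}
Let $v\in\A$ with $\|v\|_{L^\infty}<M$. For $\hd$-a.e.\ $x\in J_v$ with $[v](x)\cdot\nu_v(x)>0$, and for every $\eps>0$, there are $\eta,r_0\in(0,1)$ with the following property. If $r<r_0$ and $S\subset\overline\Omega$ is an $\eta$-graph in $Q_r(x):=x+rQ^{\nu_v(x)}$, then there is $v'\in\A$, equal to $v$ outside a compact subset of $Q_r(x)$, such that
\[
\int_{Q_r(x)}|e(v')-e(v)|^2\dd y+\hd\big((J_{v'}\cap Q_r(x))\setminus S\big)\le\eps r^{d-1}.
\]
\end{lemma}

The second one turns a unit flux on a small set into a uniformly small flux, within a thin layer. We call a field $z\in SBV(\R^d;\R^d)$ \emph{piecewise constant} if $\nabla z=0$ a.e.\ and $\hd(J_z)<\infty$.

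\begin{lemma}[Spreading a flux]\label{lem:spread}
For $m\in\N$ and $t\in(0,1)$ there is $\delta=\delta(d,m,t)>0$ with the following property. Let $\Pi$ be a hyperplane with unit normal $n$, and let $b\in\R^d$ satisfy $b\cdot n=1$ and $|b|\le3$. Let $B\subset\Pi$ be bounded, with $|B|\le\delta$ and $P(B)<\infty$. Then there are a piecewise constant field $z$ and a set $U\subset\Pi+tb$ such that
\begin{itemize}
\item[(i)] $|z|\le C$, and both $\{z\ne0\}$ and $U$ are contained in
\[
B+\{s(b+y)\colon0\le s\le t,\ y\perp n,\ |y|\le1\};
\]
\item[(ii)] $\Div z\ge\hd\mres B-m^{-1}\hd\mres U$;
\item[(iii)] $|U|\le Cm|B|$, $\ P(U)\le CmP(B)$, and $\hd(J_z)\le Cm\,(|B|+tP(B))$.
\end{itemize}
\end{lemma}

Lemma~\ref{lem:spread} is proved in Appendix~\ref{sec:app}. We first deduce the theorem from Lemma~\ref{lem:local}, and then prove that lemma.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By a diagonal argument, it suffices to obtain the assertions up to errors that tend to zero with a parameter $\eps>0$.

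\emph{Step 1: Opening the crack.} By rectifiability and a covering argument, there are finitely many disjoint balls $B_j\subset\subset\Omega'$, each cut in two by a $C^1$ graph $\Sigma_j$ over a hyperplane $\nu_j^\perp$, such that $\hd(J_v\triangle\bigcup_j\Sigma_j)\le\eps$. We can arrange that either $B_j\subset\Omega$, or $\Sigma_j=\partial\Omega\cap B_j$ and $\nu_j$ points into $\Omega$. Let $B_j^+$ be the side of $\Sigma_j$ to which $\nu_j$ points. Let $\varphi_j$ be a smooth function with $0<\varphi_j\le M$ in $B_j$ and $\varphi_j=0$ elsewhere. Then $w:=\sum_j\varphi_j\nu_j\chi_{B_j^+}$ belongs to $\A$, and $[w]\cdot\nu_w>0$ on $\bigcup_j\Sigma_j$.

For small $\lambda>0$, the function $\bar v:=(1-\lambda)v+\frac\lambda2w\in\A$ and its strain are $\eps$-close in $L^2$ to $v$ and $e(v)$. Moreover, $\|\bar v\|_{L^\infty}<M$ and $\hd(J_{\bar v})\le\hd(J_v)+\eps$. The set $G:=\{x\in J_{\bar v}\cap\Gamma\colon[\bar v]\cdot\nu_{\bar v}>0\}$ satisfies
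\begin{equation}\label{eq:notG}
\hd(J_{\bar v}\setminus G)\le\hd(J_v\setminus\Gamma)+\eps .
\end{equation}

\emph{Step 2: Covering.} For a.e.\ $x\in G$ we have $\nu_{\bar v}(x)=\pm\nu_\Gamma(x)$, and Lemma~\ref{lem:local}, applied to $\bar v$, gives $\eta(x)$ and $r_0(x)$. For all sufficiently small $r<\min\{r_0(x),\eps\}$ we have
\[
r^{d-1}\le\hd(J_{\bar v}\cap Q_r(x)),\qquad\limsup_{n\to\infty}\alpha_{\eta(x)}(x,\nu_\Gamma(x),r;\Gamma_n)<\eps .
\]
For such $r$ we may also assume that $Q_r(x)\subset\Omega'$, and that either $Q_r(x)\subset\Omega$ or $\partial\Omega\cap Q_r(x)$ is an $\eta(x)$-graph. By Morse's covering theorem (see \cite{FoLe}), finitely many disjoint cubes $Q_j=Q_{r_j}(x_j)$ of this kind cover $G$ up to a set of measure $\eps$. Note that $\sum_jr_j^{d-1}\le\hd(J_{\bar v})$.

For large $n$ there are $\eta(x_j)$-graphs $S_{j,n}$ in $Q_j$ with $\hd(S_{j,n}\setminus\Gamma_n)\le\eps r_j^{d-1}$. Where $S_{j,n}$ leaves $\overline\Omega$, we replace it by the corresponding part of $\partial\Omega$. The result is again an $\eta(x_j)$-graph. As $\Gamma_n\subset\overline\Omega$, the last bound is at most doubled.

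We define $v_n\in\A$ by modifying $\bar v$ in each $Q_j$ according to Lemma~\ref{lem:local}, with $S=S_{j,n}$. Then
\begin{gather*}
\|v_n-\bar v\|_{L^2}^2+\|e(v_n)-e(\bar v)\|_{L^2}^2\le C(1+M^2)\,\eps\,\hd(J_{\bar v}),\\
\hd(J_{v_n}\setminus\Gamma_n)\le\hd(J_{\bar v}\setminus G)+\eps+3\eps\,\hd(J_{\bar v}).
\end{gather*}
Together with \eqref{eq:notG}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $x$ satisfy \eqref{eq:blow} for $\mu=\hd\mres J_v$, with density $1$, and for $\phi=|e(v)|^2$. If $x\in\partial\Omega$, we also require that $\partial\Omega$ is $C^1$ near $x$, and we take $\nu_v(x)$ to be its inner normal. We use coordinates in which $\nu_v(x)=e_d$ and $Q^{e_d}=Q$, and we set
\begin{gather*}
v_r:=v(x+r\,\cdot),\qquad\Omega_r:=(\Omega-x)/r,\qquad a^\pm:=v^\pm(x),\\
2\gamma:=(a^+-a^-)\cdot e_d>0,\qquad2\kappa:=M-\|v\|_{L^\infty}>0 .
\end{gather*}
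We will choose $m\in\N$, $h\in(0,\frac1{20})$, $\eta\in(0,h)$, and $r_0$, in this order. The symbol $o(1)$ refers to $r\to0$, uniformly in $S$. We keep the name $S$ for the rescaled graph in $Q$.

\emph{Step 1: Sobolev functions on the two sides.} By \eqref{eq:blow}, $\|e(v_r)\|_{L^2(2Q)}\to0$, and there are $\delta_r\to0$ such that
\[
\hd\big(J_{v_r}\cap2Q\cap\{|y_d|>\delta_r\}\big)\to0,\qquad2Q\cap\partial\Omega_r\subset\{|y_d|<\delta_r\}.
\]
We apply Theorem~\ref{thm:CCS} to $v_r$ in $(-1,1)^{d-1}\times(\delta_r,1+\delta_r)$, which is a translate of a fixed box. By Korn's inequality and extension, the resulting Sobolev function has the form $\rho+\vartheta$. Here $\rho$ is an infinitesimal rigid motion and $\|\vartheta\|_{H^1(\R^d)}\le C\|e(v_r)\|_{L^2(2Q)}$. Since $v_r\to a^+$ in measure in the upper half of $Q$, we have $\rho\to a^+$ uniformly on $Q$.

Let $\lambda:=\min\{\kappa/3,\gamma/12\}$. By the coarea formula there is $\lambda'\in(\lambda,2\lambda)$ such that $\{|\vartheta|>\lambda'\}$ has volume and perimeter at most $\lambda^{-2}\|\vartheta\|_{H^1}^2$. Let $V^+$ be the sum of $\rho$ and of the projection of $\vartheta$ onto the closed ball of radius $\lambda'$.

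We define $V^-$ in the same way from the lower box, except that we take $V^-=0$ if $x\in\partial\Omega$. For small $r$, the functions $V^\pm\in H^1(Q;\R^d)$ satisfy
\begin{gather}
|V^\pm-a^\pm|\le3\lambda,\qquad\|e(V^\pm)\|_{L^2(Q)}\le C\|e(v_r)\|_{L^2(2Q)},\label{eq:V}\\
v_r=V^\pm\quad\text{a.e.\ in }(Q\cap\{\pm y_d>\delta_r\})\setminus\omega,\notag
\end{gather}
where $\omega$ does not depend on $S$, and $\Ld(\omega)+\hd(\partial^*\omega)=o(1)$.

Let $V:=V^+$ above $S$ and $V:=V^-$ below $S$. If $\eta\le\gamma/(4M)$, then
\begin{equation}\label{eq:open}
|V|\le M-\kappa,\qquad\Div^sV\ge\gamma\,\hd\mres S .
\end{equation}
Since $S\subset\overline{\Omega_r}$, both $V$ and $v_r$ vanish outside $\Omega_r$. Once $\delta_r\le\eta$, we thus have $V=v_r$ a.e.\ in $Q\setminus E$, where
\[
E:=\big(\omega\cup\{|y_d|\le\eta\}\big)\cap\Omega_r .
\]

\emph{Step 2: Gluing in $m$ small steps.} For $s\in[h,2h]$ consider the thin boxes
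\[
D_s:=\{|y'|_\infty<1-6h+s,\ |y_d|<s\}.
\]
For a.e.\ $s$, the traces of $V-v_r$ vanish a.e.\ on $\partial D_s\setminus E$. For $i=1,\dots,m$ we choose such a value $s_i$ in the interval $\big(h+\frac{2i-1}{2m}h,\ h+\frac{2i}{2m}h\big)$. By Fubini's theorem and the slicing inequality for the perimeter, we can require that the sections of $\omega$ by the hyperplanes containing the faces of $D_{s_i}$ have area and perimeter $o(1)$. For each of the $2dm$ faces $F$ of these boxes, the set $B_F:=F\cap E$ then satisfies
\begin{equation}\label{eq:BF}
|B_F|\le C\eta+o(1),\qquad P(B_F)\le C+o(1).
\end{equation}
Here we used that $Q\cap\partial\Omega_r$ is empty or a graph with small height and slope. Define
\[
\varphi:=\frac1m\sum_{i=1}^m\chi_{D_{s_i}},\qquad\tilde v:=\varphi V+(1-\varphi)v_r .
\]
Then $\tilde v\in SBD^2(Q)$, $|\tilde v|\le M-\kappa$, and $e(\tilde v)=\varphi\,e(V)+(1-\varphi)e(v_r)$. Since $\varphi=1$ in $D_h$ and $\Div^sv_r\ge0$, we get from \eqref{eq:open}
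\begin{gather}
\Div^s\tilde v\ge\gamma\,\hd\mres(S\cap D_h)-\frac{2M}m\sum_F\hd\mres B_F,\label{eq:divv}\\
J_{\tilde v}\tsub S\cup(J_{v_r}\setminus D_h)\cup\bigcup\nolimits_FB_F .\label{eq:Jv}
\end{gather}

\emph{Step 3: Removal of the interpenetration.} We compensate the negative term in \eqref{eq:divv} in three stages. The flux is first spread, then lifted to the height $3h$, and finally brought down to $S\cap D_h$.

For a face $F$ orthogonal to $e_k$, take $n=e_k$. Let $b_F:=e_d$ if $k=d$, and $b_F:=e_k+2e_d$ if $k<d$. Let $t:=h/(4m)$. If $\eta$ and $r$ are small, \eqref{eq:BF} allows us to apply Lemma~\ref{lem:spread} to $B_F$. This gives $z_F$ and $U_F$. The field $z_F$ is supported in a layer of thickness $t$ along $F$, and parallel faces are at distance at least $2t$. Hence
\begin{equation}\label{eq:zF}
\sum\nolimits_F|z_F|\le C .
\end{equation}

Each $U_F$ lies in $\{-2h\le y_d<3h\}$. Let $Z_F:=\{y+sb_F\colon y\in U_F,\ s>0\}\cap\{y_d<3h\}$. Its upper end $U_F'\subset\{y_d=3h\}$ is the image of $U_F$ under an affine map of bounded distortion. Put $U':=\bigcup_FU_F'$. There are $2dm$ faces and $b_F\cdot e_d\le2$, so \eqref{eq:rod} and Lemma~\ref{lem:spread}(ii) give
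\begin{equation}\label{eq:stage2}
\Div\sum_F\Big(z_F+\frac1mb_F\chi_{Z_F}\Big)\ge\sum_F\hd\mres B_F-4d\,\hd\mres U'.
\end{equation}
All the sets constructed so far lie in $\{|y'|_\infty\le1-h,\ |y_d|\le3h\}$.

For $\sigma\in\{\pm1\}^{d-1}$, let $U'_\sigma:=U'\cap\{\sigma_jy_j>0\text{ for all }j<d\}$ and $c_\sigma:=(-3\sigma,-1)$. If $\eta$ is small, each ray $y+sc_\sigma$ with $y\in U'_\sigma$ meets $S$ exactly once. This happens for some $s\in[2h,4h]$, hence at a point of $D_h$. Let $Z_\sigma$ be the union of the resulting segments from $U'_\sigma$ to $S$. By \eqref{eq:rod},
\begin{equation}\label{eq:stage3}
\Div(c_\sigma\chi_{Z_\sigma})\ge\hd\mres U'_\sigma-C\,\hd\mres(S\cap D_h).
\end{equation}

Now consider the piecewise constant field
\[
z:=\frac{2M}m\Big(\sum_F\Big(z_F+\frac1mb_F\chi_{Z_F}\Big)+4d\sum_\sigma c_\sigma\chi_{Z_\sigma}\Big),
\]
which has compact support in $Q$. By \eqref{eq:zF}--\eqref{eq:stage3}, there is a dimensional constant $C_0$ such that
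\begin{equation}\label{eq:z}
|z|\le\frac{C_0M}m,\qquad\Div z\ge\frac{2M}m\sum_F\hd\mres B_F-\frac{C_0M}m\,\hd\mres(S\cap D_h).
\end{equation}
The cylinders $Z_F$ and $Z_\sigma$ have length at most $Ch$. Thus \eqref{eq:BF} and Lemma~\ref{lem:spread}(iii) imply
\begin{equation}\label{eq:Jz}
\hd(J_z\setminus S)\le C_m(\eta+h)+o(1),
\end{equation}
where $C_m$ depends only on $d$ and $m$.

The field $z$ vanishes outside $\Omega_r$. This needs to be checked only if $x\in\partial\Omega$, when $Q\cap\Omega_r$ is the epigraph of a function with slope less than $1/2$. The first two stages start from $B_F\subset\Omega_r$ and move in directions $\xi$ with $\xi_d\ge|\xi'|/2$, so they stay in $\Omega_r$. The third stage takes place above $S$.

\emph{Step 4: Conclusion.} We choose $m$ with $C_0M/m\le\min\{\kappa,\gamma\}$. By \eqref{eq:divv} and \eqref{eq:z}, the function $\tilde v+z$ satisfies $|\tilde v+z|\le M$ and $\Div^s(\tilde v+z)\ge0$. It vanishes outside $\Omega_r$ and equals $v_r$ near $\partial Q$. Scaling back, we obtain $v'\in\A$.

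By \eqref{eq:blow}, $\hd((J_{v_r}\cap Q)\setminus D_h)\le Ch+o(1)$. Hence \eqref{eq:BF}, \eqref{eq:Jv}, and \eqref{eq:Jz} give
\[
r^{1-d}\,\hd\big((J_{v'}\cap Q_r(x))\setminus S\big)\le C_m(\eta+h)+o(1).
\]
Since $e(z)=0$, \eqref{eq:V} and \eqref{eq:blow} give
\[
r^{1-d}\int_{Q_r(x)}|e(v')-e(v)|^2\dd y\le Cr^{1-d}\int_{Q_{2r}(x)}|e(v)|^2\dd y=o(1).
\]
It remains to choose $h$, then $\eta$, and then $r_0$ small enough.
\end{proof}

\section{Quasistatic evolutions with unilateral contact}\label{sec:evol}

\subsection{The discrete evolutions and their limit}

Testing \eqref{eq:scheme} with $v=0$ shows that $\|e(w_n(t))\|_{L^2}$ is bounded, uniformly in $n$ and $t$. For $w\in\A$ obeying this bound, $\partial_t\F(\cdot,w)$ is uniformly bounded and has a modulus of continuity $\varpi$ independent of $w$. Moreover, $\partial_t\F(t,\cdot)$ is continuous under weak convergence. As in \cite{DFT}, we set
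\[
\theta_n(t):=\partial_t\F(t,w_n(t)),\qquad\theta(t):=\limsup_{n\to\infty}\theta_n(t),
\]
where the upper limit is taken along the subsequence fixed below.

Let $\E_n(t):=\F(t,w_n(t))+\hd(\Gamma_n(t))$. Between two nodes, $\E_n$ has derivative $\theta_n$. At the nodes it can only jump down, as one sees by testing \eqref{eq:scheme} with $w_n^{i-1}$. Hence
\begin{equation}\label{eq:dEI}
\E_n(s)\le\E_n(t)+\int_t^s\theta_n\dd\tau\qquad\text{for }0\le t\le s\le T.
\end{equation}
In particular, $\hd(\Gamma_n(T))$ is bounded. From \eqref{eq:scheme} and the stability of $(w_0,\Gamma_0)$ we also get
\begin{equation}\label{eq:dS}
\F(t,w_n(t))\le\F(t,v_n)+\hd(J_{v_n}\setminus\Gamma_n(t))+o(1)
\end{equation}
for every $t$ and every sequence $v_n\in\A$ with bounded strains in $L^2$.

We pass to the subsequence given by Theorem~\ref{thm:helly} and define $\Gamma(t):=\Gamma_0\cup\Sigma(t)$. By Theorem~\ref{thm:comp} we have $\Sigma(0)\tsub\Gamma_0$, so we may take $\Gamma(0)=\Gamma_0$. Then $\Gamma(t)\tsub\Gamma(s)$ for $t\le s$, and
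\begin{equation}\label{eq:mu}
\mu_0=\hd\mres\Gamma_0,\qquad\mu_t\ge\hd\mres\Gamma(t).
\end{equation}

The errors in the following estimates are measured by
\[
R(t,s):=\int_t^s\theta\dd\tau-(s-t)\theta(s)+(s-t)\varpi(s-t).
\]
For every $\tau\in(0,T]$ and $\delta>0$ there is a partition $0=t_0<\dots<t_N=\tau$ with
\begin{equation}\label{eq:riem}
\sum_{i=1}^NR(t_{i-1},t_i)\le\delta .
\end{equation}
Indeed, take the points of $(a+h\mathbb{Z})\cap(0,\tau)$ as interior nodes. Since $\theta$ is bounded and measurable, the mean of $\sum_i(t_i-t_{i-1})\theta(t_i)$ over $a\in(0,h)$ equals $\int_0^\tau\theta+O(h)$.

\subsection{Cracks are created with multiplicity one}

The next lemma bounds the crack produced between two times away from the old crack. Its proof uses no transfer of jumps.

\begin{lemma}\label{lem:key}
For $0\le t<s\le T$,
\[
(\mu_s-\mu_t)(\R^d\setminus\Gamma(t))\le\hd(\Gamma(s)\setminus\Gamma(t))+R(t,s).
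\]
\end{lemma}

\begin{proof}
Take a subsequence along which $\theta_n(s)\to\theta(s)$ and $w_n(s)$ converges weakly to some $w\in\A$. By Definition~\ref{def:sigma}(i), $J_w\tsub\Gamma(s)$. Let $K\subset\Gamma(t)$ be compact, and let $\varphi\in C_c^\infty(\R^d;[0,1])$ equal $1$ near $K$. By \eqref{eq:convex},
\[
v_n:=\varphi\,w_n(s)+(1-\varphi)w\in\A .
\]
With $e_n:=e(w_n(s)-w)\rightharpoonup0$, we have $e(v_n-w)-\varphi e_n\to0$ in $L^2$. Expanding the quadratic form gives
\[
\F(t,v_n)-\F(t,w_n(s))=\frac12\int_\Omega(\varphi^2-1)\,\mathbb{C}e_n:e_n\dd x+o(1)\le o(1).
\]
Furthermore, $J_{v_n}\tsub(\Gamma_n(s)\cap\operatorname{supp}\varphi)\cup(\Gamma(s)\setminus K)$, and $\hd\mres(\Gamma_n(s)\setminus\Gamma_n(t))\wstar\mu_s-\mu_t$. Hence \eqref{eq:dS} yields
\[
\F(t,w_n(t))\le\F(t,w_n(s))+(\mu_s-\mu_t)(\operatorname{supp}\varphi)+\hd(\Gamma(s)\setminus K)+o(1).
\]
On the other hand, \eqref{eq:dEI} and Fatou's lemma give
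\[
\F(s,w_n(s))+(\mu_s-\mu_t)(\R^d)\le\F(t,w_n(t))+\int_t^s\theta\dd\tau+o(1).
\]
We add the two inequalities and use
\[
\F(s,w_n(s))-\F(t,w_n(s))\ge(s-t)\big(\theta_n(s)-\varpi(s-t)\big).
\]
In the limit we find
\[
(\mu_s-\mu_t)(\R^d\setminus\operatorname{supp}\varphi)\le\hd(\Gamma(s)\setminus K)+R(t,s).
\]
Now let $\operatorname{supp}\varphi$ shrink to $K$, and then let $\hd(\Gamma(t)\setminus K)\to0$.
\end{proof}

\begin{proposition}\label{prop:evolflat}
Let $\tau\in[0,T]$. Every subsequence of $(\Gamma_n(\tau))_n$ has a further subsequence which is flat along $\Gamma(\tau)$.
\end{proposition}

\begin{proof}
Almost every point of $\Gamma_0$ is a density point of the intersection of $\Gamma_0$ with a $C^1$ hypersurface. Since $\Gamma_0\subset\Gamma_n(\tau)$, the condition in Definition~\ref{def:flat} holds at these points. We may thus assume $\tau>0$ and consider only $\Gamma(\tau)\setminus\Gamma_0$.

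\emph{Step 1: A telescoping sum.} Take a partition of $[0,\tau]$ satisfying \eqref{eq:riem}. After adding $\hd$-null sets, which preserves Lemma~\ref{lem:key}, we may assume that the sets $\Gamma(t_i)$ increase with $i$. Let $\Delta_j:=\Gamma(t_j)\setminus\Gamma(t_{j-1})$. The sets $\Delta_j$ with $j\ge i$ are disjoint subsets of $\R^d\setminus\Gamma(t_{i-1})$, and $\mu_0(\Delta_j)=0$. Therefore
\begin{align*}
\sum_{j=1}^N\mu_{t_j}(\Delta_j)&=\sum_{i=1}^N\sum_{j=i}^N(\mu_{t_i}-\mu_{t_{i-1}})(\Delta_j)\\
&\le\sum_{i=1}^N(\mu_{t_i}-\mu_{t_{i-1}})(\R^d\setminus\Gamma(t_{i-1}))\le\sum_{j=1}^N\hd(\Delta_j)+\delta .
\end{align*}
By \eqref{eq:mu}, $\Theta(\mu_{t_j},\cdot)\ge1$ a.e.\ on $\Delta_j$. Chebyshev's inequality then gives, for all $\eps>0$,
\[
\sum_{j=1}^N\hd\big(\{x\in\Delta_j\colon\Theta(\mu_{t_j},x)>1+\eps\}\big)\le\delta/\eps .
\]
Let $I\subset[0,\tau]$ be the countable set of all nodes of such partitions for $\delta=1,\frac12,\frac13,\dots$. We conclude that, for every $\eps>0$ and a.e.\ $x\in\Gamma(\tau)\setminus\Gamma_0$,
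\begin{equation}\label{eq:born}
x\in\Sigma(t)\quad\text{and}\quad\Theta(\mu_t,x)\le1+\eps\qquad\text{for some }t\in I .
\end{equation}

\emph{Step 2: Flatness.} For $t\in I$, let $(v_n^t)_n$ be the sequence given by Definition~\ref{def:sigma}(ii) for $\Gamma_n(t)$. From the given subsequence we extract one along which $|e(v_n^t)|$ converges weakly in $L^2$ for all $t\in I$. Fix $\eta'\in(0,1)$ and use \eqref{eq:born} with $\eps=\eps(d,\eta')$. Proposition~\ref{prop:flat} and the inclusion $\Gamma_n(t)\subset\Gamma_n(\tau)$ show that, for a.e.\ $x\in\Gamma(\tau)\setminus\Gamma_0$,
\[
\limsup_{r\to0}\ \limsup_{n\to\infty}\ \alpha_\eta(x,\nu_{\Gamma(\tau)}(x),r;\Gamma_n(\tau))\le\eta'\qquad\text{for all }\eta\ge\eta' .
\]
We finish by letting $\eta'\to0$ along a sequence.
\end{proof}

\subsection{Stability, energy balance, and convergence}

\begin{proof}[Proof of Theorems~\ref{thm:ex} and~\ref{thm:conv}]
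Irreversibility is already known.

\emph{Step 1: Stability.} Fix $t\in[0,T]$. By Theorem~\ref{thm:comp} and Proposition~\ref{prop:evolflat}, there is a subsequence, depending on $t$, along which $\theta_n(t)\to\theta(t)$, $w_n(t)$ converges weakly to some $w(t)\in\A$, and $(\Gamma_n(t))_n$ is flat along $\Gamma(t)$. Then $w(0)=w_0$, $J_{w(t)}\tsub\Gamma(t)$, and
\begin{equation}\label{eq:power}
\partial_t\F(t,w(t))=\theta(t).
\end{equation}
In particular, the power is bounded and measurable. Given $v\in\A$, we insert the sequence from Theorem~\ref{thm:transfer} into \eqref{eq:dS} and obtain
\[
\F(t,w(t))\le\liminf_{n\to\infty}\F(t,w_n(t))\le\F(t,v)+\hd(J_v\setminus\Gamma(t)).
\]

\emph{Step 2: Energy balance.} Lower semicontinuity, \eqref{eq:dEI}, \eqref{eq:mu}, and Fatou's lemma give $\E(\tau)\le\E(0)+\int_0^\tau\theta$. For the converse, let $t<s$ and test the stability at time $t$ with $w(s)$. By \eqref{eq:power},
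\[
\E(s)-\E(t)\ge\F(s,w(s))-\F(t,w(s))\ge\int_t^s\theta-R(t,s).
\]
Summing over a partition as in \eqref{eq:riem} and letting $\delta\to0$, we get $\E(\tau)\ge\E(0)+\int_0^\tau\theta$. This proves Theorem~\ref{thm:ex}.

\emph{Step 3: Convergence.} Fix $t$, and let $\tilde w$ be the weak limit of an arbitrary weakly convergent subsequence of $w_n(t)$. Then $J_{\tilde w}\tsub\Gamma(t)$. Along this subsequence, stability, \eqref{eq:mu}, \eqref{eq:dEI}, and the energy balance give
\begin{align*}
\E(t)\le\F(t,\tilde w)+\hd(\Gamma(t))&\le\liminf_{n\to\infty}\F(t,w_n(t))+\mu_t(\R^d)\\
&\le\limsup_{n\to\infty}\E_n(t)\le\E(t).
\end{align*}
Thus equality holds throughout. It follows that $\mu_t=\hd\mres\Gamma(t)$ and that $\F(t,w_n(t))\to\F(t,\tilde w)=\F(t,w(t))$. Convergence of the quadratic energies implies $e(w_n(t))\to e(\tilde w)$ strongly in $L^2$.

Both $\tilde w$ and $w(t)$ minimize $\F(t,\cdot)$ on the convex set $\{v\in\A\colon J_v\tsub\Gamma(t)\}$. By strict convexity in the strain, $e(\tilde w)=e(w(t))$. The limits therefore do not depend on the subsequence, and Theorem~\ref{thm:conv} follows.
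\end{proof}

\appendix

\section{An auxiliary construction}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
We may assume $\Pi=\R^{d-1}\times\{0\}$ and $n=e_d$. It suffices to treat $b=e_d$. Indeed, let $A$ be the shear which fixes $\Pi$ and maps $e_d$ to $b$. It acts by translations on horizontal hyperplanes, and the divergence of $Az\circ A^{-1}$ is the image of the measure $\Div z$ under $A$.

For $j\ge0$ we set
\[
k_j:=2^{j+1}m,\qquad t_j:=(1-2^{-j})t,\qquad\rho_j:=t_{j+1}-t_j .
\]

\emph{Step 1: The sets.} Let $B_0:=B$. Given $B_j\subset\R^{d-1}$ and points $y_{j,1},\dots,y_{j,k_j}$ in the unit ball of $\R^{d-1}$, define
\[
B_{j,l}:=B_j+\rho_jy_{j,l},\qquad U_j:=\bigcup_lB_{j,l},\qquad B_{j+1}:=\bigcup_{l\ne l'}(B_{j,l}\cap B_{j,l'}).
\]
Choose the points $y_{j,l}$ independently and uniformly at random. Write $G^0$ for the set of points at which a set $G$ has density $0$. A given point lies outside $(B_{j,l})^0$ with probability at most $C\rho_j^{1-d}|B_j|$. Since
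\[
P(G\cap H)\le\mathcal{H}^{d-2}(\partial^*G\setminus H^0)+\mathcal{H}^{d-2}(\partial^*H\setminus G^0),
\]
Fubini's theorem bounds the expected area and perimeter of $B_{j,l}\cap B_{j,l'}$ by $C\rho_j^{1-d}|B_j|^2$ and $C\rho_j^{1-d}|B_j|P(B_j)$, respectively. By Markov's inequality, the points can be chosen so that
\begin{gather*}
|B_{j+1}|\le q_j|B_j|,\qquad P(B_{j+1})\le q_jP(B_j),\\
\text{where}\quad q_j:=Cm^2t^{1-d}\,2^{(d+1)j}|B_j| .
\end{gather*}
We fix $\delta$ so small that $q_0\le2^{-d-1}$. By induction, $q_j\le2^{-d-1}$ for all $j$. Consequently,
\begin{equation}\label{eq:sums}
\sum_jk_j|B_j|\le Cm|B|,\qquad\sum_jk_jP(B_j)\le CmP(B).
\end{equation}

\emph{Step 2: The field.} Let $Z_{j,l}:=\{(x'+(s-t_j)y_{j,l},\,s)\colon x'\in B_j,\ t_j<s<t_{j+1}\}$, and define
\[
z:=\sum_{j\ge0}\frac1{k_j}\Big(\sum_{l=1}^{k_j}(y_{j,l},1)\,\chi_{Z_{j,l}}+e_d\,\chi_{U_j\times(t_{j+1},t)}\Big),\qquad U:=\Big(\bigcup_jU_j\Big)\times\{t\}.
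\]
By \eqref{eq:sums}, the perimeters of all these cylinders sum to at most $Cm(|B|+tP(B))$. Hence the series converges in $BV$, the field $z$ is piecewise constant, and (iii) holds. The sets $Z_{j,l}$ with different $j$ lie in disjoint layers, and $\sum_jk_j^{-1}=m^{-1}$. Thus $|z|\le\sqrt2+1$. Every point of $B_j$ is within distance $t_j$ of a point of $B$, and every point of $U_j$ within distance $t_{j+1}$. This gives (i).

By \eqref{eq:rod}, $\Div z$ is concentrated on the hyperplanes at the heights $t_j$, $j\ge0$, and $t$. Its density at height $0$ is $\chi_B$. At height $t_{j+1}$ it is
\[
\chi_{B_{j+1}}+\frac1{k_j}\chi_{U_j}-\frac1{k_j}\sum_{l=1}^{k_j}\chi_{B_{j,l}}\ge0,
\]
because a point outside $B_{j+1}$ belongs to at most one of the sets $B_{j,l}$. At height $t$ the density is $-\sum_jk_j^{-1}\chi_{U_j}$, which is at least $-m^{-1}$ on $U$ and vanishes elsewhere. This proves (ii).
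\end{proof}

\begin{thebibliography}{99}

\bibitem{ACD} L.~Ambrosio, A.~Coscia, G.~Dal Maso, \emph{Fine properties of functions with bounded deformation}, Arch. Ration. Mech. Anal. 139 (1997), 201--238.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AMM} H.~Amor, J.-J.~Marigo, C.~Maurini, \emph{Regularized formulation of the variational brittle fracture with unilateral contact: numerical experiments}, J. Mech. Phys. Solids 57 (2009), 1209--1229.

\bibitem{BCD} G.~Bellettini, A.~Coscia, G.~Dal Maso, \emph{Compactness and lower semicontinuity properties in $SBD(\Omega)$}, Math. Z. 228 (1998), 337--351.

\bibitem{CCS} F.~Cagnetti, A.~Chambolle, L.~Scardia, \emph{Korn and Poincar\'e--Korn inequalities for functions with a small jump set}, Math. Ann. 383 (2022), 1179--1216.

\bibitem{Cha} A.~Chambolle, \emph{A density result in two-dimensional linearized elasticity, and applications}, Arch. Ration. Mech. Anal. 167 (2003), 211--233.

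\bibitem{CCF} A.~Chambolle, S.~Conti, G.~A.~Francfort, \emph{Approximation of a brittle fracture energy with a constraint of non-interpenetration}, Arch. Ration. Mech. Anal. 228 (2018), 867--889.

\bibitem{CDOV} A.~Chang, D.~D\k{a}browski, T.~Orponen, M.~Villa, \emph{Structure of sets with nearly maximal Favard length}, Anal. PDE 17 (2024).

\bibitem{CF} V.~Crismale, M.~Friedrich, \emph{Equilibrium configurations for epitaxially strained films and material voids in three-dimensional linear elasticity}, Arch. Ration. Mech. Anal. 237 (2020), 1041--1098; arXiv:1910.03845.

\bibitem{CF26} V.~Crismale, M.~Friedrich, \emph{Quasistatic evolution of cohesive-type fracture}, arXiv:2607.02261.

\bibitem{CFS} V.~Crismale, M.~Friedrich, F.~Solombrino, \emph{Integral representation for energies in linear elasticity with surface discontinuities}, arXiv:2005.06866.

\bibitem{DFT} G.~Dal Maso, G.~A.~Francfort, R.~Toader, \emph{Quasistatic crack growth in nonlinear elasticity}, Arch. Ration. Mech. Anal. 176 (2005), 165--225.

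\bibitem{DL} G.~Dal Maso, G.~Lazzaroni, \emph{Quasistatic crack growth in finite elasticity with non-interpenetration}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 257--290.

\bibitem{DT} G.~Dal Maso, R.~Toader, \emph{A model for the quasi-static growth of brittle fractures: existence and approximation results}, Arch. Ration. Mech. Anal. 162 (2002), 101--135.

\bibitem{FoLe} I.~Fonseca, G.~Leoni, \emph{Modern methods in the calculus of variations: $L^p$ spaces}, Springer, 2007.

\bibitem{FL} G.~A.~Francfort, C.~J.~Larsen, \emph{Existence and convergence for quasi-static evolution in brittle fracture}, Comm. Pure Appl. Math. 56 (2003), 1465--1500.

\bibitem{FM} G.~A.~Francfort, J.-J.~Marigo, \emph{Revisiting brittle fracture as an energy minimization problem}, J. Mech. Phys. Solids 46 (1998), 1319--1342.

\bibitem{FS} M.~Friedrich, F.~Solombrino, \emph{Quasistatic crack growth in 2d-linearized elasticity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 27--64.

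\bibitem{GP} A.~Giacomini, M.~Ponsiglione, \emph{Non-interpenetration of matter for $SBV$ deformations of hyperelastic brittle materials}, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008), 1019--1041.

\bibitem{KS} D.~Knees, A.~Schr\"oder, \emph{Computational aspects of quasi-static crack propagation}, Discrete Contin. Dyn. Syst. Ser. S 6 (2013), 63--99.

\bibitem{Lab} C.~Labourie, \emph{Uniform rectifiability of brittle fractures in linear elasticity}, arXiv:2602.20381.

\bibitem{LL} C.~Labourie, A.~Lemenant, \emph{Uniform concentration property for Griffith almost-minimizers}, arXiv:2312.03614.

\end{thebibliography}

\end{document}
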